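\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cM}{\mathcal{M}}
\title{GOE level statistics for a harmonic oscillator with point scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \cite{Seba}, \v{S}eba proposed to create wave chaos by adding a point scatterer to an integrable system. Later studies predict that many scatterers produce the level statistics of the Gaussian Orthogonal Ensemble (GOE). In this paper, we prove this prediction for explicit operators which contain no randomness. We add $k$ fixed scatterers to an anisotropic harmonic oscillator in $\mathbb{R}^3$, and we show that the high-energy level statistics are those of the GOE, up to an error which tends to zero with $1/k$. With infinitely many scatterers, we obtain a single Schr\"odinger operator whose spacing distribution converges exactly to the Gaudin--Mehta law. The eigenvalues are recovered from a $k\times k$ matrix, by the method used by Najnudel \cite{Naj} for minors of invariant infinite matrices.
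\end{abstract}

\section*{Introduction}
According to Bohigas, Giannoni and Schmit \cite{BGS84}, the high eigenvalues of a chaotic quantum system with time-reversal symmetry should locally look like the bulk limit of the GOE, the $\Sine$ process. Such statistics have been established for many \emph{random} operators. Examples are Wigner matrices \cite{EY}, discrete Schr\"odinger operators on long boxes with vanishing noise \cite{VV14} and, very recently, random regular graphs of fixed degree \cite{OA1,HHW}, also with weak disorder \cite{OA2}. For a given differential operator, one can only average over the energy. We know of no comparable result in this setting, apart from operators built from a prescribed spectrum by inverse spectral theory.

\v{S}eba \cite{Seba} introduced point scatterers as the simplest model of this phenomenon. One scatterer is a perturbation of rank one. Bogomolny, Gerland and Schmit \cite{BGS01} computed its effect on a Poissonian spectrum and found level repulsion, but not GOE statistics. Rudnick and Uebersch\"ar \cite{RU} obtained rigorous results for one scatterer on a flat torus: in dimension two, at fixed coupling, the spacing distribution is unchanged. Numerical and semiclassical studies \cite{CS,LMW,Yur} indicate that GOE statistics appear when the number of scatterers grows. To our knowledge, this has not been proven for any system.

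The problem is related to infinite random matrices. Pickrell \cite{Pic}, and Olshanski and Vershik \cite{OV}, show that the ergodic unitarily invariant infinite Hermitian matrices are made of a scalar part, a Gaussian part and a series $\sum_\ell c_\ell\,\xi_\ell\xi_\ell^*$, suitably centered. Najnudel \cite{Naj} proves that the extreme eigenvalues and eigenvectors of the minors recover the $c_\ell$ and the $\xi_\ell$. His method is to keep finitely many terms, whose vectors are almost orthogonal, and to bound the operator norm of the others. Now, $k$ scatterers are described by a $k\times k$ matrix which is a series of the same type, with one term for each unperturbed level. Its inverse is another such series, with one term for each \emph{perturbed} level. We show that the first matrix has GOE statistics near zero, and we apply the method of \cite{Naj} to the second one. The vectors of the second series are not independent, and we get their near orthogonality from a computation of a Hilbert--Schmidt norm.

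We carry out this plan for a harmonic oscillator in $\mathbb{R}^3$. Its levels are the values of a linear form, and we prove that the values of its eigenfunctions at fixed points become independent when the energy is averaged. This is the only source of randomness.

Several other ideas are borrowed. Tao and Vu \cite{TV} read small singular values from a submatrix of the inverse. The evolution of a local spectrum under successive one-dimensional extensions is studied by Najnudel and Vir\'ag \cite{NV}, and Himwich \cite{Him} uses it to prove bulk universality. Our treatment of distant levels adapts the mean value argument of Aizenman and Warzel \cite{AW}. Propositions \ref{local} and \ref{fixed} follow the strategy described in \cite{EY}, and the second one relies on a theorem of Landon, Sosoe and Yau \cite{LSY}.

\section{Point scatterers and statement of our main result}
We fix positive numbers $\omega_1,\omega_2,\omega_3$ which form a basis over $\mathbb{Q}$ of a real cubic field, and we consider
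$$H_0=-\Delta+\omega_1^2q_1^2+\omega_2^2q_2^2+\omega_3^2q_3^2\qquad\text{on }L^2(\mathbb{R}^3).$$
For $n\in\mathbb{Z}_{\ge0}^3$, its eigenvalues are $E_n=\sum_i\omega_i(2n_i+1)$, and its normalized eigenfunctions $\varphi_n$ are products of Hermite functions. Let $G_z$ be the kernel of $(H_0-z)^{-1}$. For distinct points $x_1,\dots,x_k$, define the matrix $Q(z)$ by
$$Q_{ab}(z)=G_z(x_a,x_b)\quad(a\ne b),\qquad Q_{aa}(z)=\lim_{q\to x_a}\Big(G_z(q,x_a)-\frac1{4\pi|q-x_a|}\Big).$$
Then
\begin{equation}\label{Qseries}
Q_{ab}(z)-Q_{ab}(z')=\sum_n\varphi_n(x_a)\varphi_n(x_b)\Big(\frac1{E_n-z}-\frac1{E_n-z'}\Big).
\end{equation}
We recall the standard construction of point interactions by Krein's formula (see \cite{AGHH}).

\begin{proposition}\label{krein}
For each real matrix $\alpha=\operatorname{Diag}(\alpha_1,\dots,\alpha_k)$, there is a self-adjoint operator $H_k$, bounded below and with discrete spectrum, whose resolvent has kernel
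$$G_z(q,q')+\sum_{a,b}G_z(q,x_a)\,[(\alpha-Q(z))^{-1}]_{ab}\,G_z(x_b,q').$$
For real $E$ outside both spectra, the number of eigenvalues of $H_k$ below $E$ exceeds that of $H_0$ by the number of positive eigenvalues of $Q(E)-\alpha$.
\end{proposition}

The value $\alpha_a=+\infty$ corresponds to the absence of the $a$-th scatterer. We say that the points are \emph{admissible} if, for each $i\in\{1,2,3\}$, the coordinates $x_{1,i},\dots,x_{k,i}$ are linearly independent over $\mathbb{Q}$.

The mean counting function of the levels is $\overline N(E)=E^3/(48\omega_1\omega_2\omega_3)$. For an operator $H$ with eigenvalues $\lambda_1\le\lambda_2\le\cdots$, let $\mathcal{L}(H,\Lambda)$ be the law of
$$\sum_j\delta_{\overline N(\lambda_j)-U},\qquad U\text{ uniform on }[0,\overline N(\Lambda)].$$
We metrize the vague topology, and we denote by $d$ the associated bounded-Lipschitz distance between laws. The process $\Sine$ has intensity one.

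\begin{theorem}\label{main}
There exists a sequence $\epsilon_k\to0$, depending only on $\omega$, such that for all admissible $x_1,\dots,x_k$ and all real $\alpha_1,\dots,\alpha_{k-1}$,
$$\limsup_{\Lambda\to\infty}\ \sup_{\alpha_k\in\mathbb{R}}\ d\big(\mathcal{L}(H_k,\Lambda),\Sine\big)\le\epsilon_k .$$
\end{theorem}

\begin{remark}
One can take $\omega=(1,2^{1/3},2^{2/3})$, $\alpha=0$ and $x_a=\sqrt{p_a}\,(1,1,1)$, where $p_a$ is the $a$-th prime. We obtain no rate for $\epsilon_k$. We do not treat smooth potentials, for which the conjecture of \cite{BGS84} is not affected by our result. We do not treat flat tori either, because we lack an analogue of Proposition \ref{phases} for them.
\end{remark}

The uniformity in $\alpha_k$ allows us to switch on the scatterers one after the other, and then to remove the error.

\begin{proposition}\label{single}
Let $(x_a)_{a\ge1}$ be a sequence whose initial segments are admissible. If $\alpha_1,\alpha_2,\dots$ increase fast enough, then $H_k$ converges in norm resolvent sense to an operator $H$ with discrete spectrum, and $\mathcal{L}(H,\Lambda)$ converges to $\Sine$ when $\Lambda\to\infty$. Moreover, for all $s>0$,
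$$\frac1m\,\#\{j\le m:\ \overline N(\lambda_{j+1})-\overline N(\lambda_j)\le s\}\underset{m\to\infty}{\longrightarrow}1+\mathcal{E}'(s),$$
where $\mathcal{E}(s)$ is the probability that $\Sine$ has no point in $[0,s]$. The limit is the Gaudin--Mehta distribution function.
\end{proposition}

\begin{proof}
Given $\alpha_1,\dots,\alpha_{k-1}$, choose $\Lambda_k\ge\Lambda_{k-1}+1$, with $\Lambda_0=1$, such that the distance in Theorem \ref{main} is at most $\epsilon_k+1/k$ for all $\Lambda\ge\Lambda_k$ and all $\alpha_k$. By Krein's formula, for $\alpha_k$ large, $(H_k+2)^{-1}-(H_{k-1}+2)^{-1}$ is a positive operator of rank one, whose norm tends to zero with $1/\alpha_k$. We require this norm to be at most $2^{-k}\Lambda_k^{-5}$. Then $(H_k+2)^{-1}$ converges in norm to a compact, positive and injective operator, which we write $(H+2)^{-1}$.

For $\Lambda_k\le\Lambda\le\Lambda_{k+1}$, the resolvents of $H$ and $H_k$ differ by at most $\Lambda^{-5}$. Their eigenvalues below $2\Lambda$ then differ by $\mathcal{O}(\Lambda^{-3})$, that is by $\mathcal{O}(\Lambda^{-1})$ after applying $\overline N$. This gives the convergence of $\mathcal{L}(H,\Lambda)$.

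Since $k\le\Lambda$, it also shows that $\overline N(\lambda_m)\sim m$. If $d_j$ denotes the $j$-th rescaled gap, the convergence of the hole probabilities means that $m^{-1}\sum_{j\le m}(d_j-s)_+\to\mathcal{E}(s)$. These functions of $s$ are convex and $\mathcal{E}$ is differentiable, so the derivatives converge as well.
\end{proof}

The proof of Theorem \ref{main} has three parts. We first solve a model with finitely many levels and independent amplitudes. We then establish some estimates on the oscillator, and we finally reduce the theorem to the model.

\section{The case of finitely many levels with independent amplitudes}
Let $\xi=2^{3/2}\cos\theta_1\cos\theta_2\cos\theta_3$, where the $\theta_i$ are independent uniform angles. This variable is bounded and symmetric, it has a density, $\mathbb{E}[\xi^2]=1$ and $\mathbb{E}[\xi^4]=27/8$. Let $\sigma$ be the uniform probability on the simplex $\{s_i>0,\ s_1+s_2+s_3=1\}$, and let $\nu$ be the law under $\sigma$ of
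$$W(s)=\frac1{4\pi\sqrt{s_1s_2s_3}}.$$
We have $W>0.4$, $\int W\,d\nu=1$ and $\int W^{3/2}d\nu<\infty$.

For each $k$, we are given finitely many deterministic levels $y_\ell\in\mathbb{R}$, weights $W_\ell\ge1/3$, and a real symmetric $k\times k$ matrix $A$ of rank at most one. The vectors $\xi_\ell\in\mathbb{R}^k$ have i.i.d.\ coordinates distributed as $\xi$. We put
$$M(\zeta)=\sum_\ell\frac{W_\ell\,\xi_\ell\xi_\ell^T}{y_\ell-\zeta}-A,\qquad P(\zeta)=\det M(\zeta)\prod_\ell(y_\ell-\zeta).$$
With $\psi(t,W)=W^2/((|t|+W)(|t|+1))$, which is integrable for $dt\,d\nu$, we make four assumptions when $k\to\infty$.
\begin{itemize}
\item[(A1)] $k^{-1}\sum_\ell\psi(y_\ell/k,W_\ell)\,\delta_{(y_\ell/k,W_\ell)}$ converges weakly to $\psi\,dt\,d\nu$.
\item[(A2)] $\sum_\ell W_\ell y_\ell/(y_\ell^2+k^2)\to0$.
\item[(A3)] $\#\{\ell:|y_\ell|\le rW_\ell\}\le r\log^2r$ for all $r\ge k$.
\item[(A4)] $\#\{\ell:r\le y_\ell\le2r,\ W_\ell\le1\}\ge c_0r$ for $k\le r\le k^2$, with $c_0>0$ fixed.
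\end{itemize}
Almost surely, the $\xi_\ell$ span $\mathbb{R}^k$. Then $\im M(\zeta)$ is positive definite for $\im\zeta>0$, and the zeros $z_j$ of the polynomial $P$ are real. We list them with multiplicity.

\begin{proposition}\label{model}
Let $\zeta_0$ be uniform on $[-\epsilon k,\epsilon k]$ and independent of the $\xi_\ell$. The upper limit, when $k\to\infty$, of the distance between $\Sine$ and the law of $\sum_j\delta_{z_j-\zeta_0}$ is bounded by a function of $\epsilon$ which tends to zero with $\epsilon$.
\end{proposition}

An event is called \emph{very likely} if it fails with probability $\mathcal{O}(k^{-D})$ for every $D$. We use two classical facts. If $B$ is independent of $\xi_\ell$, the Hanson--Wright inequality \cite{RV} shows that very likely
\begin{equation}\label{HW}
|\xi_\ell^TB\xi_\ell-\tr B|\le k^{0.01}\|B\|_{\HS}.
\end{equation}
By \cite[Theorem 5.39]{Ver}, there is $C_0$ such that very likely, for a given set $I$,
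\begin{equation}\label{wishart}
\sum_{\ell\in I}\xi_\ell\xi_\ell^T\ge k\quad\text{if }|I|\ge C_0k .
\end{equation}

In what follows, $\zeta=\mathcal{O}(k)$, $\im\zeta\ge0$, and $\zeta$ is not a level. We put
$$b_\ell=\frac{y_\ell-\zeta}{W_\ell},\qquad L=k^{1.9},\qquad g=k^{-0.94},\qquad J=\{\ell:|y_\ell|\le LW_\ell\}.$$
Note that $\im b_\ell\le0$ and $|b_\ell|+k\asymp|y_\ell|/W_\ell+k$. By (A3), $|J|\le k^2$ and
\begin{equation}\label{sums}
\sum_{\ell\in J}\frac1{|b_\ell|+k}\le C\log^3k,\qquad\sum_{\ell\notin J}|b_\ell|^{-p}\le\frac{C\log^2k}{L^{p-1}}\quad(p=2,3).
\end{equation}
By (A4), $J$ contains two disjoint sets $I_1,I_2$ of $\lceil C_0k\rceil$ indices, on which $W_\ell\le1$ and $|b_\ell|\asymp k$. Finally, uniformly for $h$ in a compact subset of the upper half-plane,
\begin{equation}\label{ipi}
\sum_\ell\frac1{b_\ell-kh}\longrightarrow i\pi .
\end{equation}
Indeed, $\sum_\ell W_\ell/(y_\ell-ik)\to i\pi$ by (A1) and (A2). The difference of the two sums is $k^{-1}\sum_\ell f(y_\ell/k,W_\ell)$, where
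$$f(t,W)=\frac W{t-\zeta/k-Wh}-\frac W{t-i}$$
is $\mathcal{O}(\psi)$ and has integral zero in $t$.

\begin{proposition}\label{local}
Let $V=\sum_{\ell\in J}b_\ell^{-1}\xi_\ell\xi_\ell^T+\sum_{\ell\notin J}b_\ell^{-1}-A$ and $h(\mu)=-k^{-1}\tr(V+\mu)^{-1}$. Then $h(\mu)+1/(\mu+i\pi)$ tends to zero in probability, uniformly on the domain $|\re\mu|\le1$, $g\le\im\mu\le10$.
\end{proposition}

\begin{proof}
Since $\im V\ge0$, the matrix $N=-(V+\mu)^{-1}$ satisfies $\|N\|\le1/\im\mu$ and $\|N\|_{\HS}^2\le k\im h/\im\mu$. Removing $A$, or one term of the first sum, changes $N$ by a matrix of rank one and of norm at most $2/g$. We can therefore assume $A=0$.

Let $N^{(\ell)}$ be obtained by removing the term $\ell\in J$, and let $q_\ell=\xi_\ell^TN^{(\ell)}\xi_\ell$. The rank-one formula gives
\begin{equation}\label{rankone}
N\xi_\ell=\frac{b_\ell}{b_\ell-q_\ell}\,N^{(\ell)}\xi_\ell .
\end{equation}
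Taking the trace of $N(V+\mu)=-1$, we get
$$\frac1k\sum_{\ell\in J}\frac{q_\ell}{b_\ell-q_\ell}+\Big(\mu+\sum_{\ell\notin J}b_\ell^{-1}\Big)h=-1 .$$
Fix a compact subset $K$ of the upper half-plane. It is very likely that \eqref{HW} holds for all the $N^{(\ell)}$ and all $\mu$ in a grid of mesh $k^{-3}$. On this event, if $h(\mu)\in K$, then $|q_\ell-kh|\le Ck^{0.98}$ and $|b_\ell-q_\ell|\ge c(|b_\ell|+k)$. By \eqref{sums}, we can replace $q_\ell$ by $kh$, and $b_\ell^{-1}$ by $(b_\ell-kh)^{-1}$ for $\ell\notin J$, with total error $o(1)$. Hence, by \eqref{ipi},
\begin{equation}\label{boot}
h(\mu)\in K\quad\Longrightarrow\quad h(\mu)=-\frac1{\mu+i\pi}+o(1).
\end{equation}
We take $K$ containing a neighbourhood of all these limiting values. Since $h$ is $g^{-2}$-Lipschitz, \eqref{boot} propagates to the whole domain as soon as $h(i)\in K$.

It remains to bound $\im h(i)$ from below. By (A1), at most $k/4$ indices satisfy $|b_\ell|\le k/10$. Let $V'$ be $V+i$ without the corresponding terms. Over the remaining indices, (A1) gives $\sum|b_\ell|^{-2}=\mathcal{O}(1/k)$, and a comparison with \eqref{ipi} at $h=i$ gives $\sum b_\ell^{-1}=\mathcal{O}(1)$. Therefore $\mathbb{E}\|V'\|_{\HS}^2\le Ck$. With probability at least $1-C/T$, we have $\|V'\|_{\HS}^2\le Tk$. Then $V+i$ has at least $k/2$ singular values below $2\sqrt T$, and $\im h(i)\ge\|N\|_{\HS}^2/k\ge1/(8T)$. As $|h(i)|\le1$ and $T$ is arbitrary, the result follows.
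\end{proof}

We now use the following case of \cite[Theorem 2.2]{LSY}. Let $\Gamma$ be a $k\times k$ GOE matrix with off-diagonal variance $1/k$. Let $D$ be deterministic and real diagonal, with $\|D\|\le k^{10}$. Assume that its Stieltjes transform satisfies $c\le\im m_D(\mu)\le C$ for $|\re\mu|\le k^{-1/4}$ and $g\le\im\mu\le10$, and let $k^{-0.92}\le t\le k^{-0.6}$. Let $m_t$ be the solution of $m_t(\mu)=m_D(\mu+tm_t(\mu))$ in the upper half-plane, and $\rho_t(e)=\pi^{-1}\im m_t(e+i0)$. Then, for $|e|\le k^{-1/4}/2$, all the correlation functions of $D+\sqrt t\,\Gamma$, rescaled around $e$ by $k\rho_t(e)$, converge vaguely to those of $\Sine$.

\begin{proposition}\label{fixed}
If $\zeta$ is real, the point process of the eigenvalues of $-kM(\zeta)/\pi^2$ converges in law to $\Sine$.
\end{proposition}

\begin{proof}
We have $M(\zeta)=V+\sum_{\ell\notin J}Y_\ell/b_\ell$, with $Y_\ell=\xi_\ell\xi_\ell^T-1$. The entries of $Y_\ell$ on and above the diagonal are centered and uncorrelated. Their variance is $19/8$ on the diagonal and $1$ elsewhere. Let $M'$ be obtained by replacing the $Y_\ell$, for $\ell\notin J$, by independent Gaussian matrices $Y'_\ell$ with the same covariance. For a real symmetric $X$ and $\im w>0$, put $S_X(w)=\tr(-kX-w)^{-1}$.

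We first study $M'$. In distribution, $-M'=-V+\Delta+\sqrt t\,\Gamma$, where $t=k\sum_{\ell\notin J}b_\ell^{-2}$ and $\Delta$ is diagonal with i.i.d.\ Gaussian entries of variance $3t/(8k)$. By (A4) and \eqref{sums},
$$ck^{-0.9}\le t\le Ck^{-0.9}\log^2k .$$
Very likely $\|\Delta\|\le k^{-0.945}=o(g)$. By the resolvent identity, the Stieltjes transform of $-V+\Delta$ then satisfies the conclusion of Proposition \ref{local}. We condition on this matrix and diagonalize it.

We also truncate its eigenvalues at $\pm k^{10}$. This changes $S_{M'}(w)$ by $\mathcal{O}(k^{-8})$. Indeed, both resolvents at $w/k$ have norm $\mathcal{O}(k)$, even after multiplication by the corresponding diagonal matrix, so they are $\mathcal{O}(k^{-9})$ on the truncated coordinates, and the resolvent identity gives the claim. Let $D$ be the truncated matrix.

For $\mu=o(1)$ in the upper half-plane, the map $m\mapsto m_D(\mu+tm)$ sends a fixed small disc around $i/\pi$ into an $o(1)$-neighbourhood of $i/\pi$. It has a fixed point there, so $\rho_t(e)\to\pi^{-2}$ uniformly for $|e|\le k^{-1/4}/2$. The theorem of \cite{LSY} at $e=0$ shows that the eigenvalues of $-kM'$ converge to $\Sine$ dilated by $\pi^2$. Applied along arbitrary sequences of energies, it also bounds uniformly the mean number of these eigenvalues in the unit intervals of $[-k^{3/4}/3,k^{3/4}/3]$. Hence the variables $\im S_{M'}(w)$ converge jointly in law to the Poisson transforms of the limiting process.

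We now replace the $Y_\ell$ by the $Y'_\ell$ one at a time. Let $X$ be one of the intermediate matrices, with the term which is being replaced removed. We claim that very likely
\begin{equation}\label{theta}
\Theta:=\frac1k\tr\big|(X+w/k)^{-1}\big|\le C_wk^{0.06}.
\end{equation}
To see this, let $N=-(X+\mu)^{-1}$ with $\im\mu=g$, and define $N^{(\ell)}$ and $q_\ell$ as before for $\ell\in I_1$. By \eqref{rankone}, $\im\xi_\ell^TN\xi_\ell\le b_\ell^2/\im q_\ell$. By \eqref{HW} applied to $\im N^{(\ell)}$, we have $\im q_\ell\ge\frac12\tr\im N-Ck^{0.96}$. If $\tr\im N\ge k$, summing over $I_1$ and using \eqref{wishart} gives $k\tr\im N\le Ck^3/\tr\im N$. So $\tr\im N\le Ck$ in all cases. Every interval of length $g$ in $[-1,1]$ thus contains $\mathcal{O}(kg)$ eigenvalues of $X$, which implies \eqref{theta}.

Let $R=|(X+w/k)^{-1}|$, and let $Y$ be $Y_\ell$ or $Y'_\ell$. By \eqref{HW} or by Gaussian concentration, very likely
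$$\|R^{1/2}YR^{1/2}\|\le Ck^{0.01}\tr R\le Ck^{1.07}.$$
In the resolvent expansion of $S_{X+\tau Y}(w)$, the coefficient of $\tau^p$ is then at most $\Theta(Ck^{1.07})^p$. The series converges for $|\tau|\le1/|b_\ell|$.

Let $F(X)$ be a smooth function, with bounded derivatives, of finitely many values $\im S_X(w)$. The third derivative of $F(X+\tau Y)$ on this range of $\tau$ is very likely $\mathcal{O}(k^{3.39})$, and it is always at most $k^C\|Y\|^3$. The terms of order at most two in Taylor's formula have the same expectation for $Y_\ell$ and $Y'_\ell$. Hence, by \eqref{sums},
$$\big|\mathbb{E}F(M(\zeta))-\mathbb{E}F(M')\big|\le Ck^{3.39}\sum_{\ell\notin J}|b_\ell|^{-3}\longrightarrow0 .$$
Since convergence of Poisson transforms implies vague convergence, the proof is complete.
\end{proof}

From now on, $N(\zeta)=-M(\zeta)^{-1}$. This rational function has positive imaginary part in the upper half-plane. Its poles are therefore real and simple, and we can write
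\begin{equation}\label{poles}
N(\zeta)=B_0+\zeta B_1+\frac k{\pi^2}\sum_j\frac{u_ju_j^T}{z_j-\zeta},\qquad B_1\ge0,\quad u_j\in\mathbb{R}^k,
\end{equation}
with $B_0$ real symmetric and one vector $u_j$, possibly zero, for each zero of $P$. To check this count, let $\Xi$ have columns $\sqrt{W_\ell}\,\xi_\ell$. Then $N$ is the lower right block of the inverse of
$$\begin{pmatrix}\operatorname{Diag}(y_\ell-\zeta)&\Xi^T\\ \Xi&A\end{pmatrix},$$
whose determinant is $\pm P$. The poles of this inverse are simple. The range of each residue lies in the kernel of the matrix, whose dimension is at most the order of vanishing of $P$.

The next result plays the role of the law of large numbers in \cite{Naj}.

\begin{proposition}\label{gram}
Fix $\epsilon\in(0,1]$ and put $\eta=\epsilon k$. With probability tending to one,
$$\|N(i\eta)\|\le\frac C\epsilon,\qquad\sum_{|z_j|,|z_m|\le2\eta}\big(\langle u_j,u_m\rangle-\delta_{j,m}\big)^2\le C\epsilon\eta,$$
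where $C$ does not depend on $\epsilon$.
\end{proposition}

\begin{proof}
Let $\zeta=\eta w$, with $w$ fixed in the upper half-plane. All limits below are in probability. Applying \eqref{wishart} to $I_1$ and to $I_2$, we get $\im M(\zeta)\ge c_w\epsilon$, even after removing any one term. So $N=N(\zeta)$ and all the $N^{(\ell)}$ have norm $\mathcal{O}(1/\epsilon)$, which gives the first bound.

By \eqref{sums}, $\mathbb{E}\|M(\zeta)-V\|_{\HS}^2=o(k)$. Proposition \ref{local} then shows that $-k^{-1}\tr(M(\zeta)+\mu)^{-1}\to-1/(\mu+i\pi)$ on an open set of values of $\mu$. These functions are analytic and bounded for $\im\mu>-c_w\epsilon/2$. By Vitali's theorem at $\mu=0$,
\begin{equation}\label{traces}
k^{-1}\tr N\to i/\pi,\qquad k^{-1}\tr N^2\to-1/\pi^2 .
\end{equation}
By \eqref{HW}, uniformly in $\ell\in J$, we have $q_\ell=ik/\pi+o(k)$ and $\|N^{(\ell)}\xi_\ell\|^2=\|N\|_{\HS}^2+o(k)$. For $\ell\notin J$, both quantities are $\mathcal{O}_\epsilon(k)$, since $\xi$ is bounded.

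We apply \eqref{rankone} to the logarithmic derivative of $P$, and to the identity $\im N=N(\im M)N^*$. This gives
\begin{align}
\sum_j\frac1{z_j-\zeta}&=\sum_\ell\frac1{y_\ell-\zeta-W_\ell q_\ell},\label{count}\\
\tr\im N&=\im\zeta\sum_\ell\frac{W_\ell\|N^{(\ell)}\xi_\ell\|^2}{|y_\ell-\zeta-W_\ell q_\ell|^2}.\label{ward}
\end{align}
By \eqref{sums}, the indices outside $J$ contribute $o(1)$ to the imaginary part of \eqref{count}, and $o(k)$ to \eqref{ward}. For the other indices, we use (A1).

The imaginary part of \eqref{count} tends to $\pi$ for every $w$, and so does $\pi^2k^{-1}\tr\im N$, by \eqref{traces}. Hence both measures $\eta^{-1}\sum_j\delta_{z_j/\eta}$ and $\eta^{-1}\sum_j\|u_j\|^2\delta_{z_j/\eta}$ converge vaguely to the Lebesgue measure, with bounded Poisson transforms. With $p_j=(1+z_j^2/\eta^2)^{-1}$, we deduce
\begin{equation}\label{first}
\frac1\eta\sum_jp_j^2\to\frac\pi2,\qquad\frac1\eta\sum_jp_j^2\|u_j\|^2\to\frac\pi2 .
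\end{equation}
At $w=i$, \eqref{ward} gives
$$\frac1\pi=\frac{\|N\|_{\HS}^2}k\;\pi^2\epsilon\int\frac W{W+\pi\epsilon}\,d\nu+o(1).$$
The integral is at least $1/(1+3\pi\epsilon)$. Using \eqref{traces}, we get
$$\|\im N\|_{\HS}^2=\frac12\big(\|N\|_{\HS}^2-\re\tr N^2\big)\le k\Big(\frac1{2\pi^3\epsilon}+C\Big).$$
On the other hand, $\im N(i\eta)\ge(\pi^2\epsilon)^{-1}\sum_jp_ju_ju_j^T$ by \eqref{poles}, and so
$$\frac1\eta\sum_{j,m}p_jp_m\langle u_j,u_m\rangle^2\le\frac\pi2+C\epsilon .$$
Combining this with \eqref{first}, we obtain
$$\frac1\eta\sum_{j,m}p_jp_m\big(\langle u_j,u_m\rangle-\delta_{j,m}\big)^2\le C\epsilon+o(1).$$
Since $p_j\ge1/5$ for $|z_j|\le2\eta$, the result follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
We work on the event of Proposition \ref{gram}, and we put $T=\epsilon^{-1/4}$. As in \cite{Naj}, we isolate the largest terms:
$$\frac{\pi^2}kN(\zeta_0)=\sum_{|z_j-\zeta_0|\le T}\frac{u_ju_j^T}{z_j-\zeta_0}+B .$$
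To bound $B$, we subtract $\re N(i\eta)$ in \eqref{poles}. For $|z-\zeta_0|>T$ and $k$ large,
$$\Big|\frac1{z-\zeta_0}-\frac z{z^2+\eta^2}\Big|\le\frac{3\eta}T\,\frac\eta{z^2+\eta^2},$$
whereas $|z|\le2\eta$ for the other values of $z$. Since all the matrices $u_ju_j^T$ and $B_1$ are positive, we get
$$\|B\|\le\frac{\pi^2}k\Big(\|\re N(i\eta)\|+\frac{3\eta}T\|\im N(i\eta)\|\Big)\le\frac CT .$$

A given pair of zeros is within distance $T$ of $\zeta_0$ with probability at most $T/\eta$. By Proposition \ref{gram}, the squared Hilbert--Schmidt distance between the identity and the Gram matrix of the isolated vectors has mean at most $CT\epsilon$. This distance is thus at most $\epsilon^{1/4}$, outside an event of probability $C\epsilon^{1/4}$. In this case, the non-zero eigenvalues of the isolated sum are the numbers $1/(z_j-\zeta_0)$, up to factors in $[1-\epsilon^{1/4},1+\epsilon^{1/4}]$.

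Let $v_m$ be the $m$-th smallest positive eigenvalue of $-kM(\zeta_0)/\pi^2$, so that $1/v_m$ is the $m$-th largest eigenvalue of $\pi^2N(\zeta_0)/k$. Let $z_{(m)}$ be the $m$-th zero to the right of $\zeta_0$. Weyl's inequality gives
$$\Big|\frac1{v_m}-\frac1{z_{(m)}-\zeta_0}\Big|\le C\epsilon^{1/4}\Big(1+\frac1{v_m}\Big),$$
and the same holds to the left of $\zeta_0$. Proposition \ref{fixed} applies to every deterministic sequence of values of $\zeta_0$, hence also to the random one. The $v_m$ and their negative analogues therefore converge jointly to the successive points of $\Sine$, which proves the result.
\end{proof}

\section{Preliminary estimates on the oscillator}
In this section, $k$ and the admissible points are fixed. We start with the Green function far from the real axis.

\begin{proposition}\label{macro}
When $\Lambda\to\infty$, the matrix $4\pi^2\Lambda^{-1/2}Q(\Lambda\lambda)$ tends to $i\pi\sqrt\lambda$ times the identity, locally uniformly for $\im\lambda>0$.
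\end{proposition}

\begin{proof}
By the Feynman--Kac formula, the heat kernels of $H_0$ and $-\Delta$ differ by $\mathcal{O}(t^{-1/2})$, locally uniformly in space. For $\lambda<0$, their Green functions at $\Lambda\lambda$ then differ by $\mathcal{O}(\Lambda^{-1/2})$. The free Green function is $e^{i\sqrt z|q-q'|}/(4\pi|q-q'|)$, which gives the limit for $\lambda<0$. For a real vector $u$, the functions $u^TQ(\Lambda\lambda)u$ are analytic outside $\mathbb{R}_+$, and their imaginary part has the sign of $\im\lambda$. We conclude by Vitali's theorem.
\end{proof}

We choose $\delta=\delta(\Lambda)\ge1/\log\Lambda$, tending to zero so slowly that
\begin{equation}\label{delta}
4\pi^2\Lambda^{-1/2}Q(\Lambda+\delta\Lambda w)\longrightarrow i\pi
\end{equation}
locally uniformly for $\im w>0$. Let $E$ be uniform on $[\Lambda,(1+\delta)\Lambda]$, and let $\rho=\overline N'(\Lambda)=\Lambda^2/(16\omega_1\omega_2\omega_3)$. We define
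$$y_n=\rho(E_n-E),\qquad s_{n,i}=\frac{\omega_i(2n_i+1)}\Lambda,\qquad W_n=\frac1{4\pi\sqrt{s_{n,1}s_{n,2}s_{n,3}}},$$
$$\Phi_n=2\pi\rho^{1/2}\Lambda^{-1/4}\big(\varphi_n(x_a)\big)_{a\le k},\qquad\cM(\zeta)=4\pi^2\Lambda^{-1/2}Q(E+\zeta/\rho).$$
By \eqref{Qseries}, $\cM$ is the series $\sum_n\Phi_n\Phi_n^T/(y_n-\zeta)$, regularized by a real constant. We denote by $\cM_R$ the finite sum over $|y_n|\le R$. For these indices, $\sum_is_{n,i}\to1$, and $W_n\ge1/3$ when $\Lambda$ is large.

\begin{proposition}\label{levels}
(i) If $R$ is fixed, and $f(y,s)$ is piecewise continuous and $\mathcal{O}((s_1s_2s_3)^{-1/2})$, then
$$\mathbb{E}\sum_{|y_n|\le R}f(y_n,s_n)\underset{\Lambda\to\infty}{\longrightarrow}\int_{-R}^R\int f\,d\sigma\,dy .$$
(ii) Let $F(s_1,s_2,t)$ be smooth, with compact support in $\{s_1,s_2>0,\ s_1+s_2<1\}$. For $\Lambda$ large, every value of $E$ and $1\le r\le\Lambda$,
$$\Big|\frac1r\sum_nF(s_{n,1},s_{n,2},y_n/r)-\iint F\,d\sigma\,dt\Big|\le\frac{C_F}r .$$
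\end{proposition}

\begin{proof}
After integration in $E$, the expectation in (i) is a Riemann sum over the $(1+o(1))\rho\delta\Lambda$ lattice points with $E_n\in[\Lambda,(1+\delta)\Lambda]$. The points with $\min_is_{n,i}<\theta$ contribute $\mathcal{O}(\sqrt\theta)$, which proves (i).

In (ii), we can sum over all $n\in\mathbb{Z}^3$, and we apply Poisson summation. The affine map $n\mapsto(s_{n,1},s_{n,2},y_n/r)$ has determinant $1/(2r)$, and $d\sigma=2\,ds_1ds_2$. The zero frequency then gives the main term. The other frequencies are
$$\kappa=\Big(\frac\Lambda{2\omega_1}\Big(p_1-\frac{p_3\omega_1}{\omega_3}\Big),\ \frac\Lambda{2\omega_2}\Big(p_2-\frac{p_3\omega_2}{\omega_3}\Big),\ \frac{rp_3}{2\omega_3\rho}\Big),\qquad p\in\mathbb{Z}^3\setminus\{0\}.$$
A basis of a real cubic field is badly approximable \cite[Chapter V]{Cas}: for $p_3\ne0$, we have $\max_{i\le2}|p_i-p_3\omega_i/\omega_3|\ge c|p_3|^{-1/2}$. In this case $(\kappa_1^2+\kappa_2^2)|\kappa_3|\ge cr$. If $p_3=0$, then $|\kappa|\ge c\Lambda$. The frequencies thus form a lattice of minimal distance at least $cr^{1/3}$, and the rapid decay of $\widehat F$ gives the bound.
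\end{proof}

We now show that the average over the energy makes the amplitudes independent.

\begin{proposition}\label{phases}
Fix $R$, and let the vectors $\xi_n$ be as in Section 2, independent of $E$. Order the indices with $|y_n|\le R$ by increasing $y_n$. The laws of the finite families $(y_n,W_n,\Phi_n)$ and $(y_n,W_n,\sqrt{W_n}\,\xi_n)$ are tight, and their bounded-Lipschitz distance tends to zero when $\Lambda\to\infty$.
\end{proposition}

\begin{proof}
Let $v$ be uniform on $(4\mathbb{Z})^3\cap[0,\delta^2\Lambda]^3$ and independent of $E$. The laws of $E$ and $E'=E+2\,\omega\cdot v$ are at total variation distance $\mathcal{O}(\delta)$. By Proposition \ref{levels}(i), up to an arbitrarily small probability, the windows $|y_n|\le R$ at $E$ and at $E'$ contain a bounded number of indices, all with $\min_is_{n,i}\ge\theta$ for some fixed $\theta>0$. The window at $E'$ is then the translate by $v$ of the window at $E$. The levels $y_n$ are the same, and $W_{n+v}=W_n+o(1)$.

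The asymptotics of Hermite functions on compact sets \cite[Section 8.22]{Sze} give
$$\Phi_{n+v}(a)=\sqrt{W_n}\,2^{3/2}\prod_{i=1}^3\cos\Big(x_{a,i}\sqrt{\Lambda s_{n,i}+2\omega_iv_i}-\frac{\pi n_i}2\Big)+o(1).$$
We condition on $E$, and we let $p$ be the number of indices in the window. It is enough to show that the $3kp$ angles are asymptotically independent and uniform. The $v_i$ are independent, so we can fix $i$.

We first prove that for every $\gamma>0$, distinct indices of the window satisfy
\begin{equation}\label{separation}
|s_{n,i}-s_{n',i}|\ge c\Lambda^{-\gamma}.
\end{equation}
The vector $m=n-n'$ satisfies $|m|\le C\Lambda$ and $|\omega\cdot m|\le C\Lambda^{-2}$. Let $j\ne i$, so that $(m_i,m_j)\ne0$, and put $\overline m=\max(1,|m_i|)\max(1,|m_j|)$. Since the $\omega_i$ are algebraic and linearly independent over $\mathbb{Q}$, the theorems of Roth and Schmidt \cite{Sch} give $|\omega\cdot m|\ge c_{\gamma'}\,\overline m^{\,-1-\gamma'}$ for all $\gamma'>0$. Hence $\overline m\ge c\Lambda^{2-\gamma}$, which implies \eqref{separation}.

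By Weyl's criterion, we must show that the mean of $e^{if}$ tends to zero, where
$$f(\tau)=\sqrt\Lambda\sum_nc_n\sqrt{s_{n,i}+\tau},\qquad\tau=\frac{2\omega_iv_i}\Lambda .$$
Here the $c_n$ are fixed integer combinations of $x_{1,i},\dots,x_{k,i}$, not all trivial. By admissibility, they are not all zero. The function $f$ changes by $\mathcal{O}(\Lambda^{-1/2})$ between consecutive values of $v_i$, so we can replace the mean by an integral over $0\le\tau\le2\omega_i\delta^2$.

Each derivative of $f$ is $\mathcal{O}(\sqrt\Lambda)$. The first $p$ derivatives are obtained from the numbers $\sqrt\Lambda\,c_n(s_{n,i}+\tau)^{-1/2}$, up to non-zero constants, by a Vandermonde matrix with nodes $(s_{n,i}+\tau)^{-1}$. Taking $\gamma=1/(20p^2)$ in \eqref{separation}, we get
$$\max_{1\le j\le p}|f^{(j)}(\tau)|\ge c\Lambda^{1/2-1/(20p)}.$$
On each interval of length $\Lambda^{-1/(10p)}$, one fixed derivative $f^{(j)}$ therefore stays larger than $c\Lambda^{0.45}$ in modulus. The integral of $e^{if}$ on this interval is $\mathcal{O}(\Lambda^{-0.4/p})$, by van der Corput's lemma if $j\ge2$ and by an integration by parts if $j=1$. This is negligible with respect to the length of the interval. Since $\delta\ge1/\log\Lambda$, the proof is complete.
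\end{proof}

It remains to discard the distant levels.

\begin{proposition}\label{far}
When $\Lambda\to\infty$ and then $R\to\infty$, we have in probability
$$\cM(iR)\to i\pi,\qquad\frac1R\sum_{|y_n|\le R}\Phi_n\Phi_n^T\to2,\qquad\cM(\zeta)-\cM_R(\zeta)\to0,$$
for every fixed $\zeta$ with $\im\zeta>0$. For the entry $(1,1)$, the rate of the first convergence in $R$ depends only on $\omega$.
\end{proposition}

\begin{proof}
If $f$ is bounded, piecewise continuous and compactly supported, then
\begin{equation}\label{lln}
\frac1R\sum_nf(y_n/R)\,\Phi_n\Phi_n^T\longrightarrow\int f(t)\,dt .
\end{equation}
Indeed, Proposition \ref{phases} allows us to replace $\Phi_n$ by $\sqrt{W_n}\,\xi_n$. The terms with large $W_n$ are negligible by Proposition \ref{levels}(i). The other terms have conditional variance $\mathcal{O}(1/R)$ in each entry, and their conditional mean is given by Proposition \ref{levels}(ii). This includes the second assertion.

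Let $u$ be a real unit vector and $X=u^T\cM(iR)u$. By \eqref{lln}, applied to truncations of $1/(1+t^2)$, we have $\im X\ge\pi-o(1)$ in probability. Let $F(X)=2\pi i/(X+i\pi)$. This function is bounded by $2$ on the upper half-plane, and by $1$ where $\im X\ge\pi$. The functions
$$w\mapsto F\big(4\pi^2\Lambda^{-1/2}u^TQ(\Lambda+\delta\Lambda w+iR/\rho)u\big)$$
are analytic and bounded on the upper half-plane, and they tend to $1$ there by \eqref{delta}. Their boundary values then tend to $1$ in the weak-$*$ sense. Integrating over $w\in[0,1]$ gives $\mathbb{E}F(X)\to1$, and so
$$\mathbb{E}|F(X)-1|^2=\mathbb{E}|F(X)|^2-1+o(1)\longrightarrow0 .$$
This means that $X\to i\pi$, and the first assertion follows by polarization. For the first basis vector, the estimates used after the limit in $\Lambda$ involve neither $k$ nor the points.

Since $\im\cM(iR)\to\pi$, no mass escapes to infinity in \eqref{lln}, which therefore extends to $f(t)=\mathcal{O}(1/(1+t^2))$. We apply it to the odd function $f(t)=\mathbf{1}_{|t|>1}/t-t/(1+t^2)$, and we use
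$$\cM(\zeta)-\cM_R(\zeta)=\re\cM(iR)+\frac1R\sum_nf(y_n/R)\Phi_n\Phi_n^T+\mathcal{O}\Big(\frac{|\zeta|}R\tr\im\cM(iR)\Big).$$
All three terms tend to zero.
\end{proof}

\section{Proof of Theorem \ref{main} in the general case}
Let $Z=\sum_j\delta_{\rho(\lambda_j-E)}$, where the $\lambda_j$ are the eigenvalues of $H_k$ and $E$ is as in Section 3. On $[\Lambda,(1+\delta)\Lambda]$, we have $\overline N'=\rho(1+o(1))$, and a long range of energies is covered by consecutive intervals of this form. By convexity of $d$, it is enough to prove the theorem with the law of $Z$ in place of $\mathcal{L}(H_k,\Lambda)$.

Let $A$ be the diagonal matrix whose only non-zero entry is $A_{kk}=4\pi^2\Lambda^{-1/2}\alpha_k$. Let $Z_R$ be the process of zeros of Section 2, built from $A$, from $(y_n,W_n)_{|y_n|\le R}$ and from independent vectors $\xi_n$. We first show that for fixed $k$, the laws of $Z$ and $Z_R$ become close when $\Lambda\to\infty$ and then $R\to\infty$, uniformly in $\alpha_k$.

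For an analytic matrix function $K$ with positive definite imaginary part on the upper half-plane, put $\vartheta_K=\im\tr\log K$. This function is harmonic, with values in $[0,k\pi]$. For the functions considered here, its boundary value at $y$ is $\pi$ times the number of negative eigenvalues of $K(y)$. By Proposition \ref{krein}, for $f$ smooth and compactly supported,
\begin{equation}\label{shift}
\int f\,dZ=\sum_nf(y_n)+\frac1\pi\int f'(y)\,\vartheta_K(y)\,dy,\qquad K=\cM-4\pi^2\Lambda^{-1/2}\alpha .
\end{equation}
By the argument principle, the same formula holds for $Z_R$, with $K=M$ and the sum restricted to $|y_n|\le R$. In particular, these processes are tight. If $\im K(\zeta)$ and $\im K'(\zeta)$ are both at least $\lambda>0$, differentiation along the segment between these matrices gives
$$|\vartheta_K(\zeta)-\vartheta_{K'}(\zeta)|\le\frac k\lambda\,\|K(\zeta)-K'(\zeta)\| .$$
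This bound does not involve $A$.

Now $\Lambda^{-1/2}\alpha_a\to0$ for $a<k$. By Proposition \ref{far}, $K(\zeta)-(\cM_R(\zeta)-A)\to0$ for each $\zeta$, and the imaginary parts are bounded from below in probability. The corresponding values of $\vartheta$ are then close at each point of the upper half-plane. These values are Poisson integrals of functions bounded by $k\pi$, and Poisson kernels span a dense subspace of $L^1(\mathbb{R})$. The integrals in \eqref{shift} are therefore close as well. By the same continuity and Proposition \ref{phases}, we can then replace $\Phi_n$ by $\sqrt{W_n}\,\xi_n$ in $\cM_R$. This proves the claim.

We next check that the data $(y_n,W_n)_{|y_n|\le R}$ satisfy the assumptions of Section 2 in probability, when $\Lambda\to\infty$, then $R\to\infty$, then $k\to\infty$.
\begin{itemize}
\item In (A1), vague convergence follows from Proposition \ref{levels}(ii), and tightness follows from Proposition \ref{levels}(i).
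\item Assumption (A4) follows from Proposition \ref{levels}(ii), since $\nu(W<1)>0$.
\item By Proposition \ref{levels}(i), the count in (A3) has mean at most $2r+o(1)$. We apply Markov's inequality at $r=2^j\ge k$, where only $r\le6R$ needs to be considered. The probability of failure is $\mathcal{O}(\sum_{j\ge\log_2k}j^{-2})$.
\item By Proposition \ref{far}, $\re\cM_R(ik)_{11}\to0$. By Proposition \ref{phases}, the same is true for $\sum_nW_n\xi_n(1)^2y_n/(y_n^2+k^2)$. This sum has the expression in (A2) as its conditional mean, and its conditional variance is $\mathcal{O}(\sum_nW_n^2/(y_n^2+k^2))$. The variance tends to zero in probability, by Proposition \ref{levels}(i), because $\iint\min(1,W^2/(y^2+k^2))\,dy\,d\nu\to0$.
\end{itemize}

Suppose now that the theorem is false. There is then $c>0$ and, for infinitely many $k$, admissible points and parameters $\alpha_1,\dots,\alpha_{k-1}$ with the following property: for arbitrarily large $\Lambda$ and suitable $\alpha_k$, the law of $Z$ is at distance more than $c$ from $\Sine$. Choose $\epsilon$ such that the bound of Proposition \ref{model} is smaller than $c/2$, and let $\zeta_0$ be uniform on $[-\epsilon k,\epsilon k]$. Translating $Z$ by $\zeta_0$ amounts to shifting $E$ by $\zeta_0/\rho$, which changes its law by $o(1)$ when $\Lambda\to\infty$.

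For each of these values of $k$, we can therefore choose $R$, and then a bad value of $\Lambda$, so large that two properties hold. First, the law of $Z$ is within $1/k$ of that of $Z_R$ translated by $\zeta_0$. Second, the data satisfy (A1)--(A4) in probability along the sequence. They satisfy them almost surely along a subsequence. Conditioning on the data and applying Proposition \ref{model}, we find that the upper limit of the distance between the law of $Z$ and $\Sine$ is at most $c/2$ along this subsequence. This contradiction proves Theorem \ref{main}.

\end{document}
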